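\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{Phase coexistence for a stochastic reaction network\\ in infinitely many interacting compartments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weakly reversible stochastic reaction network, copied into finitely many compartments that exchange molecules, has exactly one stationary distribution on each communicating class. It is a long-standing problem whether infinitely many compartments can sustain more than one when there is no absorbing state. The classical test case is Schl\"ogl's second model, $0\rightleftarrows S$, $2S\rightleftarrows 3S$, with molecules performing simple random walks on $\ZZ^d$. We prove that in every dimension $d\ge2$ this process has two distinct translation-invariant stationary distributions for a nonempty open set of rate constants. Thus the model has a phase transition, and its phases coexist on a region of parameter space with nonempty interior. The result persists when compartments exit and are replaced at a small rate. For the proof we (i) show that the preference of a compartment on a flat interface for one phase depends on the direction of the interface, at fourth order in the hopping rate, (ii) convert this into estimates on transition times, and (iii) apply a Peierls argument of Toom's type to each phase.
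\end{abstract}

\section{Introduction}

Molecule counts in a small chemical system are usually described by a continuous-time Markov chain with mass-action rates. That description treats the system as well mixed. A tissue is better described as a large number of compartments, each running its own copy of the chemistry and interacting with the others. The basic question about such a model is how much of its long-time behavior is inherited from the chemistry, and how much is created by the interaction.

Anderson and Howells \cite{AH} studied this question for the model of Duso and Zechner \cite{DZ}, in which compartments enter, exit, merge and divide; see also \cite{AHR}. They showed that if compartments can exit and their number is positive recurrent, then the full model has a unique stationary distribution for every non-explosive chemistry. They computed this distribution when the compartments do not interact. The other standard model has a fixed array of compartments between which molecules hop. A finite array with weakly reversible chemistry is itself a weakly reversible network, so it is positive recurrent by the recent proofs of the chemical recurrence conjecture \cite{CC,PDZ}. In both settings uniqueness comes from the return of the whole system to a single state. This leaves open whether a large system can retain its initial condition as the number of compartments tends to infinity.

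The natural setting for that question is the array $\ZZ^d$. The resulting \emph{reaction-diffusion processes} were constructed by Chen \cite{Chen85,ChenBook}. A central example is the bistable network $0\rightleftarrows S$, $2S\rightleftarrows3S$, which Schl\"ogl \cite{Schlogl} proposed in 1972 as a model of a first-order phase transition far from equilibrium. The known theorems for positive rate constants give uniqueness. Ding, Durrett and Liggett \cite{DDL} proved ergodicity under detailed balance, Neuhauser \cite{Neuhauser} proved it for sufficiently slow hopping, and further sufficient conditions are collected in \cite{ChenBook}. Non-uniqueness is known for mean-field versions \cite{FZ}, and for models in which the empty configuration is absorbing \cite{ChenBook}. Whether a one-species mass-action model with no absorbing state can have more than one stationary distribution on the lattice has, to our knowledge, remained open; see the discussion of this problem in \cite[Chapter 9]{ChenEig}.

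In this paper we answer the question affirmatively, for Schl\"ogl's network with nearest-neighbor symmetric hopping, in every dimension $d\ge2$ (Theorem \ref{thm:main}). A sparse and a dense stationary distribution coexist on an \emph{open set} of rate constants. This contrasts with the deterministic reaction-diffusion equation, where a flat front between the two phases is at rest only on a hypersurface of parameters. We also allow compartments to exit and be replaced, which is the mechanism responsible for uniqueness in \cite{AH}.

The idea is as follows. In a large compartment the chemistry switches between a sparse and a dense state at exponentially small rates. Place a compartment on a generic hyperplane, with dense compartments on one side and sparse ones on the other. We show that the state it prefers can depend on the direction of the hyperplane. The rate constants can therefore be chosen so that the dense phase advances in one pair of opposite directions and the sparse phase advances in another. Each phase then removes droplets of the other.

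Several ingredients come from earlier work. That irreversibility and anisotropy can produce coexistence on an open set was explained by Bennett and Grinstein \cite{BG} for Toom's cellular automaton. Liu, Guo and Evans \cite{LGE} found it numerically in a version of Schl\"ogl's model with at most one particle per site, and attributed it to the dependence of front motion on direction. Our Peierls argument is Toom's \cite{Toom}, in the cycle form due to Swart, Szab\'o and Toninelli \cite{SST}; a related use is in \cite{HS}. The Hamiltonian description of rare transitions is standard \cite{FW,DMRH}, as are the coordinates in which we analyze it \cite{EK}. The main new step is the comparison of two interface directions in Proposition \ref{prop:direction}.

Throughout, $d\ge2$ is the dimension of the lattice. For $x,y\in\ZZ^d$ we write $|x|$ for the $\ell^1$ norm and $x\sim y$ when $|x-y|=1$. The letters $c$ and $C$ denote positive constants that may change from line to line.

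Section \ref{sec:model} specifies the model and states the theorem. Section \ref{sec:barriers} defines and compares the barriers between the two states of a compartment. Section \ref{sec:times} relates these barriers to transition times, and Section \ref{sec:SD} completes the proof. The standard passage to infinite volume is in the appendix.

\section{A reaction network in an array of compartments}\label{sec:model}

\subsection{The chemistry and the compartments}

There is one compartment at each $x\in\ZZ^d$, and $X_x(t)$ is the number of molecules of $S$ it contains. Each compartment runs the network
\[
0\underset{\kappa_1}{\overset{\kappa_0}{\rightleftarrows}}S,\qquad\qquad 2S\underset{\kappa_3}{\overset{\kappa_2}{\rightleftarrows}}3S
\]
with mass-action kinetics. Thus a compartment with $k$ molecules gains one (a \emph{birth}) and loses one (a \emph{death}) at the respective rates
\[
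\beta(k)=\kappa_0+\kappa_2k(k-1),\qquad \alpha(k)=\kappa_1k+\kappa_3k(k-1)(k-2).
\]
Each molecule hops to each neighboring compartment at rate $\kappa_D$. Finally, each compartment exits at rate $\kappa_E\ge0$ and is at once replaced by a new one, whose count is drawn from a fixed, finitely supported distribution $\mu$. The case $\kappa_E=0$ is the classical Schl\"ogl reaction-diffusion process.

\subsection{An explicit construction}\label{sec:construction}

Take independent unit-intensity Poisson point processes on $\RR\times(0,\infty)$: one for births and one for deaths at each site, and one for hops along each directed edge. A point $(t,v)$ triggers its transition at time $t$ if $v$ is at most the rate of that transition just before $t$. Replacements occur at the times of independent rate $\kappa_E$ Poisson processes, with independent marks of law $\mu$. Negative times will be used only for auxiliary processes.

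This construction is \emph{monotone}: each Poisson point preserves the coordinatewise order between two configurations. Indeed, every rate is a nondecreasing function of the count at the source site. A point that acts on the smaller configuration therefore acts on the larger one, and if it acts only on the larger one then the two counts at the source differ.

The \emph{process in a box} is obtained by freezing all counts outside a finite box at their initial values. Frozen compartments still emit molecules. Let $\norm\xi=\sum_xe^{-|x|}|\xi_x|$, and take as state space the set of configurations of finite norm. The next lemma is a version of Chen's construction \cite{Chen85} and is proved in the appendix.

\begin{lemma}\label{lem:construction}
As the box increases to $\ZZ^d$, the state of the process at each time converges in mean for $\norm\cdot$. The limit defines a translation-invariant Markov process $X$. If $X(0)$ is a constant configuration, the laws $t^{-1}\int_0^t\PP(X(t')\in\cdot)\,dt'$ have limit points as $t\to\infty$, and each limit point is a translation-invariant stationary distribution.
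\end{lemma}

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\delta_0\in(0,1/2)$. There are a nonempty open set $\mathcal O\subset(0,\infty)^5$, numbers $\kappa_*>0$ and $k_*>0$, and an integer $k^*>k_*$ such that the following hold whenever $(\kappa_0,\kappa_1,\kappa_2,\kappa_3,\kappa_D)\in\mathcal O$ and $0\le\kappa_E\le\kappa_*$.
\begin{enumerate}
\item[(a)] In every box, and on $\ZZ^d$, for all $x$ and all $t\ge0$,
\[
\PP\big(X_x(t)<k_*\mid X(0)\equiv0\big)\ge1-\delta_0,\qquad \PP\big(X_x(t)>k_*\mid X(0)\equiv k^*\big)\ge1-\delta_0.
\]
\item[(b)] The process on $\ZZ^d$ has translation-invariant stationary distributions $\pi^-$ and $\pi^+$ with $\pi^-(X_0<k_*)\ge1-\delta_0$ and $\pi^+(X_0>k_*)\ge1-\delta_0$. In particular, $\pi^-\ne\pi^+$.
\end{enumerate}
\end{theorem}

\begin{remark}
Both the interaction and the infinite array are needed for (b). In a box the process is irreducible and positive recurrent. If $\kappa_D=0$ and $\kappa_E>0$, the compartments are independent and each converges to the single-compartment law in \cite[Theorem 5.1]{AH}. There is no conflict with \cite{Neuhauser}, where the chemistry is fixed before the hopping rate is made small: we fix a small hopping rate and then take the volume of a compartment large. The proof does not give numerical values for $\mathcal O$, and it says nothing about $d=1$.
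\end{remark}

\section{Barriers}\label{sec:barriers}

\subsection{Choice of rate constants}

For $0<r<s<1$ write
\[
f(u)=-(u-r)(u-s)(u-1)=b(u)-a(u),\qquad b(u)=c_0+c_2u^2,\quad a(u)=c_1u+u^3,
\]
where $c_0=rs$, $c_1=r+s+rs$ and $c_2=1+r+s$. The stable roots, or \emph{wells}, are $u_-=r$ and $u_+=1$. Let
\[
w(u)=\int_r^u\log\frac{a(v)}{b(v)}\,dv .
\]
As $r\to0$, dominated convergence gives $w(1)\to2\sqrt s\arctan(1/\sqrt s)-1$. This limit is negative at $s=1/16$ and positive at $s=1/4$. Hence for each small $r$ we may choose $s\in[1/16,1/4]$ with $w(1)=0$, and we do so. Then $w$ is a double well with $w(u_\pm)=0$ and barrier $B=w(s)>0$. The value of $r$ will be fixed in Proposition \ref{prop:direction}.

The set $\mathcal O$ will be a neighborhood of the point
\begin{equation}\label{eq:rates}
\kappa_0=(c_0+h)V,\quad \kappa_1=c_1-2d\eps,\quad \kappa_2=c_2/V,\quad \kappa_3=1/V^2,\quad\kappa_D=\eps,
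\end{equation}
where $\eps>0$ and $h$ are small and $V$ is a large integer.

\subsection{The barriers of a compartment in a given environment}

Let $\Lambda=\{i\in\ZZ^d:|i|\le4\}$ and $\Lambda^*=\Lambda\setminus\{0\}$. A \emph{pattern} is a map $\sigma:\Lambda^*\to\{+,-\}$, which assigns a well to every compartment except the central one. For $u,p\in\RR^\Lambda$ define
\begin{equation}\label{eq:H}
H(u,p)=\sum_{i\in\Lambda}(e^{p_i}-1)\Big[b(u_i)-a(u_i)e^{-p_i}+h+\iota_i+\sum_{j\in\Lambda}\eps_{ij}u_je^{-p_j}\Big].
\end{equation}
The parameters are $\theta=(h,(\iota_i),(\eps_{ij}))$, where $\eps_{ij}=\eps_{ji}$ vanishes unless $i\sim j$. The \emph{physical parameters with exterior $\xi\ge0$} are
\[
\eps_{ij}=\eps\quad(i\sim j),\qquad \iota_i=\eps\,\xi\cdot\#\{j\notin\Lambda:j\sim i\}.
\]
They describe the model \eqref{eq:rates} on $\Lambda$, with no replacements and with all outside counts frozen at $\xi V$. In that model the counts divided by $V$ jump by $\zeta/V$ at rates $V\lambda_\zeta(u)+O(1)$, and collecting terms shows that
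\begin{equation}\label{eq:Hphys}
H(u,p)=\sum_\zeta\lambda_\zeta(u)(e^{p\cdot\zeta}-1).
\end{equation}

Fix $\rho>0$ with $8\rho<\min(r,s-r,1-s)$, and so small that $f'<0$ and $w''>0$ within distance $\rho$ of each well. Let $I=\prod_{i\in\Lambda^*}[u_{\sigma_i}-\rho,u_{\sigma_i}+\rho]$. Writing the central coordinate $u_0$ first, put
\[
D^-=[r-\rho,s-\rho]\times I,\qquad D^+=[s+\rho,1+\rho]\times I,\qquad D^s=[r+\rho,1-\rho]\times I,
\]
and let $m_\pm=(s+u_\pm)/2$.

We use the stable manifold theorem in the following form \cite{HPS}. If a smooth vector field depends smoothly on a parameter and has a hyperbolic zero, then the zero, and any compact piece of its stable or unstable manifold, depend smoothly on the parameter.

The \emph{deterministic flow} is $\dot u=H_p(u,0)$, which reduces to $\dot u_i=f(u_i)$ at $\theta=0$. For small $\theta$ it has equilibria $v^-,v^s,v^+$ whose central coordinates are near $r,s,1$ and whose other coordinates are near $u_{\sigma_i}$. The point $v^\pm$ attracts $D^\pm$. The two branches of the unstable curve of $v^s$ lead to $v^-$ and $v^+$. The stable manifold of $v^s$ contains a forward-invariant graph $u_0=s+O(|\theta|)$ over $I$, which we call the \emph{separatrix}.

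\begin{lemma}\label{lem:HJ}
For $\theta$ near $0$ there are functions $U^-,U^+,U^s$, defined near $D^-,D^+,D^s$ and smooth in $(u,\theta)$, and smooth functions $B^\pm(\theta)$, with the following properties for $\tau\in\{+,-\}$.
\begin{enumerate}
\item[(a)] Each of the three functions solves $H(u,\nabla U)=0$ and vanishes, with its gradient, at the corresponding equilibrium. At $\theta=0$ we have $U^\tau=\sum_iw(u_i)$, $U^s=w(u_0)-B$ and $B^\tau=B$.
\item[(b)] $B^\tau$ is the minimum of $U^\tau-U^s$ on $\{m_\tau\}\times I$.
\item[(c)] There is an orbit of $\dot u=H_p$, $\dot p=-H_u$ from $(v^\tau,0)$ to $(v^s,0)$ with $u_0(0)=m_\tau$ and $\int p\cdot du=B^\tau$. It approaches its endpoints exponentially fast, uniformly in $\theta$. As $\theta\to0$ it converges uniformly on $\RR$ to the orbit
\begin{equation}\label{eq:orbit0}
\dot u_0=-f(u_0),\quad p_0=w'(u_0),\qquad u_i=u_{\sigma_i},\quad p_i=0\quad(i\ne0).
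\end{equation}
\item[(d)] Along this orbit, $\partial_\theta B^\tau=-\int_\RR\partial_\theta H(u(t),p(t))\,dt$.
\item[(e)] The only zero of $\nabla U^\tau$ in $D^\tau$ is $v^\tau$. The function $U^s$ vanishes on the separatrix, and at every zero of $\nabla U^s$ in $D^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $\theta=0$ the Hamiltonian flow is a product of planar flows. In each plane the line $p=0$ is invariant with $\dot u=f(u)$, and the curve $p=w'(u)$ is invariant with $\dot u=-f(u)$. They cross at the roots of $f$, which are hyperbolic with eigenvalues $\pm f'$. So the unstable manifold of $(v^\tau,0)$ contains the graph of $\nabla\sum_iw(u_i)$ over a neighborhood of $D^\tau$. Likewise the stable manifold of $(v^s,0)$ contains the graph of $\nabla w(u_0)$ over a neighborhood of $D^s$.

For small $\theta$ these pieces remain graphs. The symplectic form vanishes on them, because it is preserved by a flow that contracts their tangent vectors in one direction of time. They are therefore graphs of gradients. They lie in $\{H=0\}$ because $H(u,0)=0$. This gives the functions in (a). For the induced flows $\dot u=H_p(u,\nabla U)$, the box $D^\tau$ is backward invariant and $D^s$ is forward invariant, since at $\theta=0$ the vector fields cross the faces strictly in the required direction.

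On $\{m_\tau\}\times I$ the function $U^\tau-U^s$ is a smooth perturbation of $B+\sum_{i\ne0}w(u_i)$. It has a unique minimizer $u^*$, which is interior and nondegenerate, and we define $B^\tau$ by (b). At $u^*$ the two gradients agree in all coordinates $i\ne0$. Their central coordinates are both close to $w'(m_\tau)$ and both solve $H=0$. There $\partial H/\partial p_0$ is close to $-f(m_\tau)\ne0$, so these coordinates agree too. The orbit through $(u^*,\nabla U^\tau(u^*))$ thus lies on both manifolds, and $\int p\cdot du=U^\tau(u^*)-U^s(u^*)$. The remaining claims of (c) follow from hyperbolicity and continuous dependence on $\theta$.

Differentiating $H(u,\nabla U)=0$ in $\theta$ gives $\frac d{dt}(\partial_\theta U)(u(t))=-\partial_\theta H$ along the orbit. By (a), $\partial_\theta U$ vanishes at the equilibrium. Since $\partial_\theta B^\tau=(\partial_\theta U^\tau-\partial_\theta U^s)(u^*)$, integrating over $t<0$ and $t>0$ gives (d).

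The first claim of (e) holds at $\theta=0$ with a nondegenerate zero, so it persists. If $\nabla U^s(u)=0$, the orbit of $(u,0)$ stays in $\{p=0\}$ and converges to $(v^s,0)$, so $U^s(u)=0$. If $u$ is on the separatrix, the orbit of $(u,0)$ stays over $D^s$ and enters the local stable manifold of $(v^s,0)$. By invariance it lies on the graph of $\nabla U^s$ at all times $t\ge0$. Hence $\nabla U^s(u)=0$, and so $U^s(u)=0$.
\end{proof}

For the physical parameters with pattern $\sigma$ and exterior $\xi$, put
\[
\Theta(\sigma,\xi)=B^+-B^-.
\]
We will see in Section \ref{sec:times} that the central compartment prefers the dense state when $\Theta>0$ and the sparse state when $\Theta<0$.

\subsection{Dependence on the direction of the interface}

Let $z=(2,-1,0,\dots,0)$ and $n=(-1,-2,n_3,\dots,n_d)$, where $1,n_3,\dots,n_d$ are linearly independent over the rationals. The only points of $\Lambda$ orthogonal to $n$ are $0$ and $\pm z$. For a small $\eps_0>0$ define two patterns by
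\begin{equation}\label{eq:patterns}
\sigma_i=\sgn\big((n+\eps_0z)\cdot i\big),\qquad \sigma'_i=\sgn\big((n-\eps_0z)\cdot i\big).
\end{equation}
Both equal $\sgn(n\cdot i)$ for $i\ne\pm z$, while $\sigma_{\pm z}=\pm$ and $\sigma'_{\pm z}=\mp$.

\begin{prop}\label{prop:direction}
If $r$ is small enough, there is $\Gamma>0$ such that for every fixed $M\ge0$,
\begin{equation}\label{eq:Gamma}
\Theta(\sigma,0)-\Theta(\sigma',M)=(\Gamma+o(1))\,\eps^4\qquad\text{as }(h,\eps)\to0 .
\end{equation}
Consequently, for every small $\eps>0$ there is $h$ with $|h|\le\sqrt\eps$ and $\Theta(\sigma,0)>0>\Theta(\sigma',M)$.
\end{prop}

We need two lemmas. For any small $\theta$, put $\bar u_0=0$ and let $(\bar u_i)_{i\in\Lambda^*}$ be the solution near $(u_{\sigma_i})$ of
\begin{equation}\label{eq:static}
f(\bar u_i)+h+\iota_i+\sum_j\eps_{ij}\bar u_j=0,\qquad i\in\Lambda^*.
\end{equation}
This is the steady state of the environment when the center is held empty. When comparing the two systems, unprimed quantities refer to $(\sigma,0)$ and primed ones to $(\sigma',M)$. Let $\Delta_i=\bar u_i-\bar u_i'$ and $\gamma_\pm=-f'(u_\pm)$. Note that $\gamma_\pm$ stay bounded away from $0$ and $\infty$ as $r\to0$.

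\begin{lemma}\label{lem:static}
As $(h,\eps)\to0$ we have $\Delta_i=O(\eps^{3-|i|})$ for $|i|\le2$, and
\[
\sum_{i\sim0,\ \sigma_i=\mp}\Delta_i=\pm\Big(\frac{1-r}{\gamma_+\gamma_-}+o(1)\Big)\eps^2,\qquad\quad \sum_{i\sim0}\Delta_i=(\Gamma_0+o(1))\,\eps^3,
\]
where $\Gamma_0$ stays bounded as $r\to0$.
\end{lemma}

\begin{proof}
Let $\Phi_\pm(x)=u^h_\pm+\chi_\pm x+\omega_\pm x^2+O(x^3)$ be the root of $f+h+x$ near $u_\pm$. As $h\to0$ we have $\chi_\pm\to1/\gamma_\pm$ and $\omega_\pm\to f''(u_\pm)/(2\gamma_\pm^3)$. Put $\ell=u_+^h-u_-^h$ and $\bar m=(u_+^h+u_-^h)/2$. For $1\le|i|\le3$, equation \eqref{eq:static} reads $\bar u_i=\Phi_{\sigma_i}(\eps\sum_{j\sim i}\bar u_j)$. Define
\[
J_i=\sum_{j\sim i}\Big(\bar m+\frac\ell2\sgn(n\cdot j)\Big),\qquad \hat\chi_i=\chi_{\sigma_i}+2\eps\,\omega_{\sigma_i}J_i,
\]
with $\sgn0=0$. Taking divided differences of $\Phi_{\sigma_i}$ gives, for $1\le|i|\le3$ and $i\ne\pm z$,
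\[
\Delta_i=\eps\tilde\chi_i\sum_{j\sim i}\Delta_j,\qquad \tilde\chi_i=\hat\chi_i-2\eps\bar m\,\omega_{\sigma_i}\mathbf 1_{i\sim0}+O(\eps^2).
\]
The middle term appears because $J_i$ assigns the value $\bar m$ to the origin, whereas $\bar u_0=0$. Since $J_z=J_{-z}$, we also have $\Delta_z=\ell+O(\eps)$ and $\Delta_{-z}=-\Delta_z+O(\eps^2)$.

Clearly $\Delta_i=O(\eps)$ for every $i\ne\pm z$ in $\Lambda$. Sites with $|i|\in\{1,3\}$ are not adjacent to $\pm z$, so apart from $\pm z$ they have $\Delta_i=O(\eps^2)$. Substituting twice, we get for $i\sim0$
\begin{equation}\label{eq:paths}
\Delta_i=\eps^2\Delta_z\Big(\sum_{j:\,i\sim j\sim z}\tilde\chi_i\tilde\chi_j-\sum_{j:\,i\sim j\sim-z}\tilde\chi_i\tilde\chi_j\Big)+O(\eps^4).
\end{equation}
There are three paths $0,i,j,z$. In the first two coordinates, $(i,j)$ is $((1,0),(2,0))$, $((1,0),(1,-1))$ or $((0,-1),(1,-1))$. The signs $(\sigma_i,\sigma_j)$ are $(-,-)$, $(-,+)$ and $(+,+)$. The paths to $-z$ are $0,j-z,i-z,-z$, with signs $(-,-)$, $(+,-)$ and $(+,+)$. Summing \eqref{eq:paths} over the neighbors of sign $\mp$ gives $\pm\eps^2\ell\chi_+\chi_-+O(\eps^3)$, which is the first formula.

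For the second, pair each path to $z$ with the corresponding path to $-z$. Since $n\cdot z=0$, we have $\hat\chi_{i-z}=\hat\chi_i$ and $\hat\chi_{j-z}=\hat\chi_j$. Hence
\[
\tilde\chi_i\tilde\chi_j-\tilde\chi_{j-z}\tilde\chi_{i-z}=2\eps\bar m\,(\omega_{\sigma_j}\chi_{\sigma_i}-\omega_{\sigma_i}\chi_{\sigma_j})+O(\eps^2),
\]
and so $\sum_{i\sim0}\Delta_i=2\bar m\ell(\omega_+\chi_--\omega_-\chi_+)\eps^3+O(\eps^4)$.
\end{proof}

Next we find the effect of these shifts on the barriers. Use the canonical coordinates $\varphi_i=u_ie^{-p_i}$, $q_i=e^{p_i}-1$, and let $g(u)=c_2u^2-u^3$. Then
\[
H=\sum_iq_i\Big[f(\varphi_i)+(2q_i+q_i^2)g(\varphi_i)+h+\iota_i+\sum_j\eps_{ij}\varphi_j\Big],
\]
and Hamilton's equations become
\begin{align}
\dot\varphi_i&=f(\varphi_i)+(4q_i+3q_i^2)g(\varphi_i)+h+\iota_i+\sum_j\eps_{ij}\varphi_j,\label{eq:phi}\\
\dot q_i&=-\big[f'(\varphi_i)+(2q_i+q_i^2)g'(\varphi_i)\big]q_i-\sum_j\eps_{ij}q_j.\label{eq:q}
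\end{align}
On the orbit \eqref{eq:orbit0} leaving the well $\tau$, the central coordinates are
\[
q^\tau=-\frac{f(u_0)}{b(u_0)},\qquad \varphi^\tau=\frac{b(u_0)}{c_1+u_0^2},\qquad\text{and}\qquad q^\tau\,dt=\frac{du_0}{b(u_0)}.
\]
For $\nu\in\{+,-\}$ define functions $Q$ and $\Psi$, depending on $\tau$ and $\nu$, and a number $G_\nu^\tau$ by
\begin{gather*}
Q(t)=\int_0^\infty e^{-\gamma_\nu t'}q^\tau(t+t')\,dt',\qquad \Psi(t)=\int_0^\infty e^{-\gamma_\nu t'}\big(\varphi^\tau+4g(u_\nu)Q\big)(t-t')\,dt',\\
G^\tau_\nu=\int_\RR Q\,\big(f''(u_\nu)\Psi+2g'(u_\nu)Q\big)\,dt .
\end{gather*}

\begin{lemma}\label{lem:dynamic}
As $(h,\eps)\to0$,
\[
B'^{\,\tau}-B^\tau=\eps\sum_{i\sim0}\Delta_i\int_{u_\tau}^s\frac{du}{b(u)}+\eps^2\sum_{i\sim0}\Delta_i\,G^\tau_{\sigma_i}+o(\eps^4).
\]
\end{lemma}

\begin{proof}
Consider any pattern and any parameters $\theta\to0$ with $\iota_0=0$, $0\le\eps_{ij}\le\eps$, and $\eps_{0i}=\eps$ for $i\sim0$. Take the orbit of Lemma \ref{lem:HJ}(c), and put $\psi_i=\varphi_i-\bar u_i$.

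\emph{Size of the response.} For $i\ne0$, the coefficient of $q_i$ in \eqref{eq:q} tends to $\gamma_{\sigma_i}>0$ uniformly in time. Since $q_i$ is bounded, variation of constants from $+\infty$ gives $\norm{q_i}\le C\eps\sum_{j\sim i}\norm{q_j}$, in both $L^1(\RR)$ and $L^\infty(\RR)$. Subtracting \eqref{eq:static} from \eqref{eq:phi} gives
\[
\dot\psi_i=-(\gamma_{\sigma_i}+o(1))\psi_i+(4q_i+3q_i^2)g(\varphi_i)+\sum_j\eps_{ij}\psi_j,
\]
so $\norm{\psi_i}_\infty\le C\norm{q_i}_\infty+C\eps\sum_{j\sim i}\norm{\psi_j}_\infty$. All these norms are bounded by Lemma \ref{lem:HJ}(c). By induction on $k$ they are $O(\eps^k)$ at all sites with $|i|\ge k$. Thus
\begin{equation}\label{eq:decay}
\norm{q_i}_1+\norm{q_i}_\infty+\norm{\psi_i}_\infty=O(\eps^{|i|}).
\end{equation}
For $i\sim0$, the neighbors other than $0$ contribute $O(\eps^3)$ to the two equations. It follows that $q_i/\eps\to Q$ in $L^1$ and $L^\infty$, and $\psi_i/\eps\to\Psi$ in $L^\infty$, with $\nu=\sigma_i$. Therefore the numbers
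\[
R_i=\int_\RR q_i\big[f'(\varphi_i)-f'(\bar u_i)+(2q_i+q_i^2)g'(\varphi_i)\big]dt,\qquad i\in\Lambda^*,
\]
satisfy
\begin{equation}\label{eq:R}
R_i=O(\eps^{2|i|}),\qquad\text{and}\qquad R_i=(G_{\sigma_i}^\tau+o(1))\,\eps^2\quad\text{for }i\sim0.
\end{equation}

\emph{A formula for the derivative.} Let $\hat q_i=\int q_i\,dt$, so that $\hat q_0\to\int_{u_\tau}^sdu/b$. Let $\partial$ denote differentiation along a curve of such parameters, with $h$ and $\eps$ fixed. By Lemma \ref{lem:HJ}(d),
\[
-\partial B^\tau=\sum_{i\ne0}\hat q_i\Big(\partial\iota_i+\sum_j\bar u_j\,\partial\eps_{ij}\Big)+\sum_{i,j}\partial\eps_{ij}\int q_i\psi_j\,dt.
\]
By \eqref{eq:static}, the expression in parentheses equals $-f'(\bar u_i)\partial\bar u_i-\sum_j\eps_{ij}\partial\bar u_j$. Integrating \eqref{eq:q} over $\RR$ gives $f'(\bar u_i)\hat q_i+\sum_j\eps_{ij}\hat q_j=-R_i$. Using $\eps_{ij}=\eps_{ji}$, we obtain
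\begin{equation}\label{eq:derivative}
-\partial B^\tau=\eps\,\hat q_0\sum_{i\sim0}\partial\bar u_i+\sum_{i\ne0}R_i\,\partial\bar u_i+\sum_{i,j}\partial\eps_{ij}\int q_i\psi_j\,dt .
\end{equation}

\emph{Interpolation.} In each of the two systems, lower $\eps_{ij}$ to zero on the edges joining $\{|i|=2\}$ to $\{|j|=3\}$, adjusting $\iota$ so that $\bar u$ does not change. By \eqref{eq:decay} and \eqref{eq:derivative}, this changes $B^\tau$ by $O(\eps^6)$. Now $H$, $U^\tau$ and $U^s$ split into an inner part, on $\{|i|\le2\}$, and an outer part. The outer part of $U^s$ is zero and that of $U^\tau$ has minimum zero. So $B^\tau$ depends only on the inner system, where the two patterns agree.

In the inner system, move $\bar u$ linearly from the primed to the unprimed values, defining $\iota$ by \eqref{eq:static}. Then $\partial\bar u_i=\Delta_i$ and $\partial\eps_{ij}=0$, and $\theta\to0$ uniformly along the curve. By Lemma \ref{lem:static} and \eqref{eq:R}, the sites with $|i|=2$ contribute $O(\eps^5)$ to \eqref{eq:derivative}. Moreover $\eps\sum_{i\sim0}\Delta_i$ is $O(\eps^4)$, and so is $\eps^2\Delta_i$ for each $i\sim0$. We may therefore replace $\hat q_0$ and $R_i/\eps^2$ by their limits at a cost of $o(\eps^4)$.
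\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:direction}]
The two lemmas give \eqref{eq:Gamma} with
\[
\Gamma=\Gamma_0\int_r^1\frac{du}{b(u)}+\frac{1-r}{\gamma_+\gamma_-}\big(G_-^--G_+^--G_-^++G_+^+\big).
\]
We show that $G_+^-$ dominates as $r\to0$. The constants below do not depend on $r$.

We have $b(u)\ge(r+u^2)/16$, and $|f(u)|\le u$ on $[r,1]$. So $\int_r^1du/b=O(r^{-1/2})$. The functions $\varphi^\pm$ are uniformly bounded. On the orbit leaving the dense well, $b\ge c$, so $\norm{q^+}_1$ and $\norm{q^+}_2$ are $O(1)$. On the orbit leaving the sparse well,
\[
\norm{q^-}_1=\int_r^s\frac{du}b=O(r^{-1/2}),\qquad \norm{q^-}_2^2=\int_r^s\frac{|f|}{b^2}\,du=O(r^{-1}).
\]
By Young's inequality, the term of $G_\nu^\tau$ that contains $\varphi^\tau$ is $O(\norm{q^\tau}_1)$, and the other two terms are $O\big((|g(u_\nu)|+|g'(u_\nu)|)\norm{q^\tau}_2^2\big)$. Since $g(r)$ and $g'(r)$ are $O(r)$, it follows that $G^+_+$, $G^+_-$ and $G_-^-$ are $O(r^{-1/2})$.

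For $G_+^-$ we have $q^-\ge0$, and hence $Q\ge0$. Also, for $r\le1/8$,
\[
f''(1)=2c_2-6<0,\qquad g(1)=r+s>0,\qquad g'(1)=2(r+s)-1\le-\tfrac14 .
\]
Therefore $G_+^-\le O(r^{-1/2})-\frac12\norm Q_2^2$. The orbit spends time at least $\log2$ in $[\sqrt r,2\sqrt r]$, where $q^-\ge cr^{-1/2}$. So $\norm Q_2^2\ge c/r$. We conclude that $\Gamma\ge c/r-O(r^{-1/2})$, which is positive for small $r$. Fix such an $r$ from now on.

Finally, Lemma \ref{lem:HJ}(d) at $\theta=0$ shows that both $\Theta(\sigma,0)$ and $\Theta(\sigma',M)$ equal $h\int_r^1du/b+O(h^2+\eps)$. For small $\eps$ their sum changes sign on $|h|\le\sqrt\eps$. At a zero of the sum, \eqref{eq:Gamma} gives $\Theta(\sigma,0)=-\Theta(\sigma',M)>0$.
\end{proof}

\section{Transition times}\label{sec:times}

Fix an integer $M\ge2$ and a small $\eta>0$. Given any pattern $\sigma$ and $\xi\in\{0,M\}$, the \emph{local process} on $\Lambda$ is driven by the Poisson points of Section \ref{sec:construction}, with no replacements and with the outside counts frozen at $\xi V$. After every jump, each count is truncated to the integers in its \emph{range}:
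\begin{center}
\begin{tabular}{lll}
Site && Range\\\hline
$i=0$ && $[0,MV]$\\
$\sigma_i=+$ && $[(s-\eta)V,MV]$\\
$\sigma_i=-$ && $[0,(s+\eta)V]$
\end{tabular}
\end{center}
Let $Y$ be the vector of these counts divided by $V$. Thus the environment is confined to its wells, while the center is free to switch.

\begin{prop}\label{prop:local}
There is $\eta>0$ such that the following holds for the rates \eqref{eq:rates}, for all small $\eps>0$ and $|h|\le\sqrt\eps$. If $\Theta(\sigma,\xi)>0$, there are integers $1\le T=T(V)\le e^{(B+1)V}$ such that, uniformly in $Y(0)$ as $V\to\infty$,
\begin{equation}\label{eq:local}
\PP\big(Y_0(t)<s-\eta\text{ for some }t\in[T,2T]\big)\to0,\qquad \sup_{t\in[T,2T]}\PP\big(Y_0(t)\le s+\eta\big)\to0.
\end{equation}
If $\Theta(\sigma,\xi)<0$, the same holds with the events $Y_0(t)>s+\eta$ and $Y_0(t)\ge s-\eta$, respectively.
\end{prop}

\begin{proof}
We treat $B^+>B^-$; the other case is obtained by exchanging the roles of the wells. We choose $\eta$, then $\eps\le\eta^2$, then an auxiliary $\delta\le\eta$, each sufficiently small, and finally let $V\to\infty$. The constants $c$ and $C$ do not depend on these four numbers. The times $t_0$ and $t_1$ may depend on all but $V$. Let $N^\pm$ be the closed ball of radius $\delta$ about $v^\pm$. We use three standard facts.

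\emph{Law of large numbers.} A process that jumps by $\zeta/V$ at rates $V\lambda_\zeta+O(1)$, with $\lambda_\zeta$ smooth in space and time, converges in probability to the solution of $\dot u=\sum_\zeta\zeta\lambda_\zeta$, uniformly over bounded time intervals and compact sets of initial points \cite[Chapter 11]{EthierKurtz}. This applies to $Y$ as long as the solution avoids the ends of the ranges.

\emph{Forcing.} The total jump rate is at most $CV$. Births, and deaths at sites with $Y_i\ge r/2$, have rate at least $cV$. So for small $x>0$, a prescribed sequence of at most $xV$ such moves gives the next jumps of $Y$, within one unit of time, with probability at least $e^{-CxV}$.

\emph{Gambler's ruin.} In $[r-\rho,1+\rho]$, and away from the ends of its range, $Y_i$ steps up at rate $V(b(Y_i)+O(\eta))$ and down at rate $V(a(Y_i)+O(\eta))$, whatever the other coordinates do. Suppose that $w$ is monotone between a well $u_\tau$ and a point $u'$ of this region, and that $Y_i$ starts at a point $u$ between them. Comparing the steps of $Y_i$ with those of a birth-death chain gives
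\begin{equation}\label{eq:ruin}
\PP(Y_i\text{ reaches }u'\text{ by time }t)\le(1+t)\,e^{-V(w(u')-w(u)-C\eta)} .
\end{equation}
Here we have summed over excursions from $u_\tau$, whose expected number is at most $CVt$. If $Y_i$ starts on the other side of $u_\tau$, the bound holds with $w(u)$ replaced by $0$.

\medskip\noindent\emph{Step 1: returning to a well.} Suppose $Y_0\ge s-\eta$. By forcing at most $C\eta V$ moves, we can put the center and the $+$ sites in $[s+\eta,M-\eta]$, and the $-$ sites in $[\eta,s-\eta]$. For small $\eps$ this box is invariant under the deterministic flow and is attracted to $v^+$. Hence $Y$ hits $N^+$ within some time $t_0$ with probability at least $e^{-C\eta V}$. The same holds for $N^-$ if $Y_0\le s+\eta$. Repeating the attempt, we find $t_2=e^{C\eta V}$, with a larger $C$, such that from any state
\begin{equation}\label{eq:return}
\begin{split}
\PP\big(Y_0\ge s-\eta\text{ and }Y\notin N^+\text{ throughout }[0,t_2]\big)&\le e^{-V^2},\\
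\PP\big(Y\notin N^+\cup N^-\text{ throughout }[0,t_2]\big)&\le e^{-V^2}.
\end{split}
\end{equation}

\noindent\emph{Step 2: entering the dense well.} Let $K=[r-\rho,r+\rho]\times I$. We claim that from any state in $K$, the set $N^+$ is hit within some time $t_1$ with probability at least $e^{-V(B^-+\delta)}$.

Take a long finite piece of the orbit $(u,p)$ of Lemma \ref{lem:HJ}(c) with $\tau=-$. Let $Y$ relax toward $v^-$, and force it to the lattice point nearest the start of this piece. Now multiply the rate of each jump $\zeta$ by $e^{p(t)\cdot\zeta}$. By \eqref{eq:Hphys} the limiting equation becomes $\dot u=H_p(u,p(t))$, so under the new law $Y$ follows $u(t)$. The logarithm of the likelihood ratio is
\[
V\int\big(p\cdot dY-H(Y,p)\,dt\big)+O(1)=V\int p\cdot du+o(V)
\]
in probability, since $H=0$ on the orbit. At the end of the piece, force $Y$ to a nearby point on the branch of the unstable curve of $v^s$ that leads to $v^+$, and let it relax. The two forcing costs can be made as small as we wish by lengthening the piece. This proves the claim.

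By \eqref{eq:ruin}, from $N^-$ the process stays in $K$ for a time $t_3=e^{cV}$ with probability at least $1/2$. For small $\eta$ we have $t_2\le t_3$. The events that $Y$ stays in $K$ until $jt_1$ and then hits $N^+$ by $(j+1)t_1$ are disjoint for different $j$. With \eqref{eq:return}, this shows that from any state $N^+$ is hit within time $2t_3$ with probability at least $\frac14\lfloor t_3/t_1\rfloor e^{-V(B^-+\delta)}$. Therefore, from any state,
\begin{equation}\label{eq:enter}
\EE[\text{time to hit }N^+]\le16\,t_1\,e^{V(B^-+\delta)}.
\end{equation}

\noindent\emph{Step 3: staying in the dense well.} Say that $Y$ \emph{falls} when $Y_0<s-\eta$. We claim that from any state in $N^+$,
\begin{equation}\label{eq:stay}
\PP(Y\text{ falls by time }t)\le t\,e^{-V(B^+-C\delta)}.
\end{equation}
Let $D^\circ=[r+2\rho,1-2\rho]\times\prod_{i\ne0}[u_{\sigma_i}-\rho/2,u_{\sigma_i}+\rho/2]$. Using the Euclidean distance, define near $D^s$
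\[
P(u)=c_*\dist(u,D^\circ)^2,\qquad \tilde U=U^s+B^++P .
\]
Wherever $\partial_iP\ne0$ in $D^s$, the $i$th coordinate of $H_p(u,\nabla U^s)$ has the opposite sign and is bounded away from zero. Wherever $P>0$ on $\{m_+\}\times I$, we have $U^+-U^s-B^+\ge c$. Both statements are clear at $\theta=0$ and persist for small $\theta$. By Taylor's formula and Lemma \ref{lem:HJ}(b), we can therefore fix $c_*>0$, independently of $\eta$ and $\eps$, so that
\begin{equation}\label{eq:sub}
H(u,\nabla\tilde U)\le-c|\nabla P|\quad\text{on }D^s,\qquad\quad \tilde U\le U^+\quad\text{on }\{m_+\}\times I.
\end{equation}

Start $Y$ just after it has jumped out of $N^+$. Put $Z=U^+(Y)$ until the first time that $Y_0\le m_+$, and $Z=\tilde U(Y)$ afterwards. Stop in the first stage if $Y$ enters $N^+$ or leaves $D^+$. Stop in the second stage if $Y$ leaves $D^s$ or $U^s(Y)\ge-\delta$. Since $U^s$ vanishes on the separatrix, $Y$ is stopped before it falls.

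Before stopping, the gradient of the function in use, call it $U$, is bounded away from zero. For $U^+$ this is Lemma \ref{lem:HJ}(e). If $\nabla\tilde U=0$, then \eqref{eq:sub} forces $\nabla P=0$, hence $\nabla U^s=0$ and $U^s=0$. Now $H$ is strictly convex in $p$, with $H(u,0)=0$ and $H(u,\nabla U)\le0$. So $H(u,(1-\delta)\nabla U)$ is negative and bounded away from zero. By \eqref{eq:Hphys}, the generator $\mathcal L$ of $Y$ satisfies
\[
\mathcal Le^{V(1-\delta)U}=e^{V(1-\delta)U}\big(VH(u,(1-\delta)\nabla U)+O(1)\big)\le0
\]
for large $V$. At the change of stage, $Z$ increases by at most $C/V$, by \eqref{eq:sub}. Initially $Z\le C\delta$, and $Z$ is bounded. Optional stopping thus gives, for the stopped value of $Z$,
\begin{equation}\label{eq:martingale}
\EE\,e^{VZ}\le e^{C\delta V}.
\end{equation}

Given the stopped path, the probability of falling before returning to $N^+$ is at most $e^{V(Z-B^++\delta)}$. This is trivial if $Y\in N^+$. It is also trivial if $U^s(Y)\ge-\delta$ in the second stage, because the bound is then at least $1$. In the remaining cases $Y$ has left $D^+$ or $D^s$. Lemma \ref{lem:HJ}(a) and the definition of $P$ then give
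\[
Z\ge w(Y_0\wedge1)+c-C\eta .
\]
On the other hand, \eqref{eq:ruin} with $u'=s+\eta$ and $t=t_2$, together with \eqref{eq:return}, bounds the probability in question by $e^{V(w(Y_0\wedge1)-B+C\eta)}$. (If $Y_0\le s+\eta$, this last bound is at least $1$.) Since $B^+\le B+C\eta$, the assertion follows for small $\eta$.

By \eqref{eq:martingale}, each exit from $N^+$ leads to a fall before the next return with probability at most $e^{-V(B^+-C\delta)}$. The expected number of exits by time $t$ is at most $CVt$. This proves \eqref{eq:stay}.

\medskip\noindent\emph{Step 4: conclusion.} Let $T=\lceil e^{V(B^++B^-)/2}\rceil$, and take $\delta$ small compared with $B^+-B^-$. By \eqref{eq:enter} and \eqref{eq:stay}, with probability tending to one $Y$ hits $N^+$ before $T/2$ and does not fall during $[T/2,2T]$. This gives the first limit in \eqref{eq:local}. For small $\eta$ we have $t_2\le T/2$. So for $t\in[T,2T]$, by \eqref{eq:return}, $Y$ visits $N^+$ during $[t-t_2,t]$ with probability tending to one. By \eqref{eq:ruin}, the probability that $Y_0$ then reaches $s+\eta$ by time $t$ tends to zero. Both estimates are uniform in $t$.
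\end{proof}

\section{Two stationary distributions}\label{sec:SD}

\subsection{Large counts}

Counts are unbounded, so we first show that it is unlikely for them to be very large in many places.

\begin{lemma}\label{lem:overflow}
There is $C_1$, depending only on $d$ and $\mu$, with the following property. Suppose that $V\ge1$, $\kappa_0\le2V$, $\kappa_2\le2/V$, $\kappa_3\ge1/(2V^2)$ and $\kappa_D,\kappa_E\le1$. Let $X$ be the process in a box with $X(0)\equiv0$. Then for every $M$ and every finite $\mathcal A\subset\ZZ^d\times\ZZ_{\ge0}$,
\[
\PP\Big(\max_{[j,j+1]}X_x>MV\text{ for all }(x,j)\in\mathcal A\Big)\le e^{(C_1-M/2)V|\mathcal A|}.
\]
\end{lemma}

\begin{proof}
Let $A_x(t)$ count the molecules added to $x$ by births, hops and replacements up to time $t$. Put $X=A=0$ at negative times and outside the box. Define
\[
\vartheta_x(t)=\max_{(y,j)\in\mathcal A}e^{-|x-y|-\dist(t,[j-1,j+1])},\qquad \Xi(t)=\sum_x\int_0^t\vartheta_x\,(dA_x+X_x\,dt').
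\]
Then $\vartheta_x\le1$, $|\dot\vartheta_x|\le\vartheta_x$, $\vartheta_y\le e\vartheta_x$ for $y\sim x$, and $\sum_x\int\vartheta_x\,dt\le C|\mathcal A|$. On $[0,1]$ we have $e^{2\vartheta}-1\le7\vartheta$ and $e^{-\vartheta}-1\le-\vartheta/2$. So the drift of $\exp(\Xi+\sum_x\vartheta_xX_x)$, divided by its value, is at most
\[
\sum_x\vartheta_x\Big(C+CX_x+7\beta(X_x)-\tfrac12\alpha(X_x)\Big)\le CV\sum_x\vartheta_x ,
\]
because the cubic term dominates. Hence $\EE e^{\Xi(\infty)}\le e^{C_1V|\mathcal A|}$. Finally,
\[
\max_{[j,j+1]}X_x\le\int_{j-1}^jX_x\,dt+A_x(j+1)-A_x(j-1),
\]
and each time lies in at most two of the intervals $(j-1,j+1]$. So $\Xi(\infty)\ge MV|\mathcal A|/2$ on the event in question, and Markov's inequality finishes the proof.
\end{proof}

\subsection{A Peierls argument}

The next lemma adapts the Toom cycles of \cite{SST}. We include the proof because a cause and its effect may lie in the same time block in our application.

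\begin{lemma}\label{lem:toom}
Let $E\subset\ZZ^{d+1}$ be finite and let $L$ be a linear form on $\RR^{d+1}$. Let $W$ and $F$ be random subsets of $\ZZ^{d+1}$, with $W$ finite, and let $t:W\to\RR$ be a random function. Suppose that every $v\in W\setminus F$ has \emph{parents} $v_1,v_2\in W\cap(v+E)$ with
\[
t(v_1)<t(v),\qquad t(v_2)<t(v),\qquad L(v_1-v)\ge1,\qquad L(v_2-v)\le-1 .
\]
Suppose also that $\PP(\mathcal A\subset F)\le p^{|\mathcal A|}$ for every finite $\mathcal A$. Then $\PP(v\in W)\le\sum_{m\ge1}(Cp)^m$ for every $v$, where $C$ depends only on $E$ and $L$.
\end{lemma}

\begin{proof}
The event $v\in F$ accounts for the term $m=1$. Suppose $v\in W\setminus F$. We consider closed walks in $W$ from $v$ to $v$, with steps in $E\cup-E$. Each step either lowers or raises $t$; the first lowers it and the last raises it. A \emph{valley} is an interior position of the walk where $t$ has a local minimum, and a \emph{peak} is an interior position where $t$ has a local maximum. Call the walk \emph{admissible} if every step that is not adjacent to a peak increases $L$ by at least $1$.

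The walk $v,v_1,v,v_2,v$ is admissible. The following two operations preserve admissibility.
\begin{itemize}
\item If a valley is at a point $v'\notin F$, replace it by $v',v'_1,v',v'_2,v'$, where $v'_1,v'_2$ are the parents of $v'$.
\item If two valleys are at the same point, delete the part of the walk between them.
\end{itemize}
Rank the points of $W$ in increasing order of $t$. Each operation decreases the sum of $3^{\text{rank}}$ over the valleys. So we eventually reach an admissible walk whose valleys, say $m$ of them, are at distinct points of $F$.

This walk has $m-1$ peaks. Thus all but at most $2(m-1)$ steps increase $L$ by at least $1$, and the other steps change $L$ by a bounded amount. As the walk is closed, its length is at most $Cm$. There are then at most $C^m$ possible sets of valleys, and each is contained in $F$ with probability at most $p^m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

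Fix an integer $M\ge2(C_1+B+2)$, and then $\eta$ as in Proposition \ref{prop:local}. Let $\sigma,\sigma'$ be the patterns \eqref{eq:patterns}. Fix a small $\eps$, and $h$ as in Proposition \ref{prop:direction}, so that
\[
\Theta(\sigma,0)>0>\Theta(\sigma',M).
\]
The reflection $i\mapsto-i$ turns $\sigma$ into $-\sigma$ and $\sigma'$ into $-\sigma'$, without changing the law of the central coordinate of the local process. So the conclusions of Proposition \ref{prop:local} for $\sigma$ and $\sigma'$ hold for $-\sigma$ and $-\sigma'$ as well.

Put $k_*=sV$ and $k^*=MV$. We work in an arbitrary box. For the moment take the rates \eqref{eq:rates}, with $\kappa_E\le e^{-(B+2)V}$.

\medskip\noindent\emph{The dense phase.} Let $X(0)\equiv MV$, and let $T$ be given by Proposition \ref{prop:local} for $(\sigma,0)$. Call a site $x$ \emph{wrong} at time $t$ if $X_x(t)<(s-\eta)V$. A \emph{block} is a pair $(x,k)\in\ZZ^d\times\ZZ_{\ge0}$. Let $W$ be the set of blocks for which $x$ is wrong at some time in $[kT,(k+1)T]$, and let $t(x,k)$ be the first such time. Frozen sites are never wrong, so $W$ is finite once we restrict to $k\le k_0$, for an arbitrary $k_0$.

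To the block $(x,k)$ attach two local processes on $x+\Lambda$, with patterns $\sigma$ and $-\sigma$ and exterior $0$. Start them at time $(k-1)T$ in their lowest states, and drive them by the same Poisson points as $X$. Put the block in $F$ if the center of either process is below $s-\eta$ at some time in $[kT,(k+1)T]$, or if a replacement point occurs in $x+\Lambda$ during $[(k-1)T,(k+1)T]$.

By \eqref{eq:local}, the probability that a given block is in $F$ tends to zero as $V\to\infty$. Blocks with $|x-x'|>10$ or $|k-k'|>2$ use disjoint sets of Poisson points. Any finite set $\mathcal A$ of blocks contains at least $c|\mathcal A|$ blocks that are pairwise separated in this way. Hence $\PP(\mathcal A\subset F)\le p^{|\mathcal A|}$, with $p\to0$ as $V\to\infty$.

Let $(x,k)\in W\setminus F$, and put $t_*=\max(0,(k-1)T)$, so that $t_*<t(x,k)$. Suppose that no site $x+i$ with $\sigma_i=+$ is wrong during $[t_*,t(x,k))$. Let $Y$ be the attached process with pattern $\sigma$. Then $VY\le X$ on $x+\Lambda$ at time $t_*$; for $k=0$ this holds because $X(0)\equiv MV$. The inequality persists on $[t_*,t(x,k))$. Indeed, the Poisson points preserve order, truncation from above only lowers $Y$, and truncation from below occurs only at sites where $X$ is at least $(s-\eta)V$. The center is never truncated from below, so there the inequality also holds at time $t(x,k)$. This contradicts $(x,k)\notin F$.

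Thus $W$ contains a block $v_1=(x+i,k')$ with $\sigma_i=+$, $k'\in\{k-1,k\}$ and $t(v_1)<t(x,k)$. The pattern $-\sigma$ gives in the same way a block $v_2$ with $\sigma_i=-$. By \eqref{eq:patterns}, Lemma \ref{lem:toom} applies with $E=\Lambda\times\{-1,0\}$ and with $L(x,k)$ a large multiple of $(n+\eps_0z)\cdot x$. So $\sup_v\PP(v\in W)\to0$ as $V\to\infty$, uniformly in the box.

Now let $t\in[kT,(k+1)T]$. If $(x,k)\notin F$ and no block of $(x,k)+E$ is in $W$, the comparison above holds up to time $t$. Therefore
\begin{equation}\label{eq:final}
\PP\big(X_x(t)\le k_*\big)\le\PP\big((x,k)\in F\big)+|E|\sup_v\PP(v\in W)+\PP\big(Y_0(t)\le s+\eta\big),
\end{equation}
where $Y_0$ denotes the center of $Y$. By \eqref{eq:local}, the right side tends to zero uniformly in $x$, $t$ and the box.

\medskip\noindent\emph{The sparse phase.} Let $X(0)\equiv0$, and let $T$ be given by Proposition \ref{prop:local} for $(\sigma',M)$. Now call $x$ wrong if $X_x>(s+\eta)V$. Attach to each block the local processes with patterns $\pm\sigma'$ and exterior $M$, started in their highest states. Define $W$ and $F$ as before, with ``above $s+\eta$'' in place of ``below $s-\eta$''. In addition, put $(x,k)$ in $F$ if it \emph{overflows}, meaning that some count within distance $5$ of $x$ exceeds $MV$ during $[t_*,(k+1)T]$.

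By Lemma \ref{lem:overflow} and a union bound over sites and unit time intervals, $m$ given pairwise separated blocks all overflow with probability at most
\[
\big(CTe^{-(B+2)V}\big)^m\le(Ce^{-V})^m .
\]
If $\mathcal A\subset F$, then either at least half of the blocks of $\mathcal A$ overflow, or at least half are in $F$ for one of the other reasons. Summing over the at most $2^{|\mathcal A|}$ choices of this half, we again get $\PP(\mathcal A\subset F)\le p^{|\mathcal A|}$ with $p\to0$.

For a block outside $F$, the inequality $X\le VY$ holds for as long as the $-$ sites of the pattern are not wrong. Indeed, truncation from below only raises $Y$, while truncation at $MV$ and the exterior value $MV$ preserve the inequality because there is no overflow. The rest of the argument is unchanged, with $L$ built from $n-\eps_0z$. It gives the analogue of \eqref{eq:final} for $\PP(X_x(t)\ge k_*)$.

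\medskip\noindent\emph{Conclusion.} Fix $V$ so large that the bounds obtained for both phases are less than $\delta_0/2$, and let $\kappa_*=e^{-(B+2)V}$. Keep $V$, $M$, $\eta$ and the two values of $T$ fixed. The five rate constants entered the argument only through the hypotheses of Lemma \ref{lem:overflow} and the probabilities in Proposition \ref{prop:local}. The hypotheses hold strictly at the point \eqref{eq:rates}. The local processes have finitely many states, so their laws on $[0,2T]$ depend continuously on the rate constants in total variation. Hence the bounds remain below $\delta_0$ on a neighborhood $\mathcal O$ of \eqref{eq:rates}.

This proves (a) in every box, and on $\ZZ^d$ by Lemma \ref{lem:construction}. The events $\{X_0<k_*\}$ and $\{X_0>k_*\}$ are both open and closed, so the bounds pass to limit points of the time averages. This proves (b). \qed

\section{Appendix}

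\begin{proof}[Proof of Lemma \ref{lem:construction}]
Here constants may depend on the rate constants and on $\mu$. Since $\beta-\alpha$ is a cubic with negative leading coefficient, it is at most $C-k$ and its increments are bounded above. The total count in a box therefore has drift bounded above, so the process in a box does not explode. At each site of the box,
\begin{equation}\label{eq:mean}
\frac d{dt}\EE X_x\le C-\EE X_x+\kappa_D\sum_{y\sim x}(\EE X_y-\EE X_x).
\end{equation}
Hence $\EE X_x(t)\le m_x(t)$ for every box, where $\dot m_x=C+\kappa_D\sum_{y\sim x}m_y$ and $m(0)=X(0)$. Note that $\norm{m(t)}<\infty$.

If $X$ and $X'$ use the same Poisson points, then at each site where neither is frozen,
\[
\frac d{dt}\EE|X_x-X'_x|\le C\,\EE|X_x-X'_x|+\kappa_D\sum_{y\sim x}\EE|X_y-X_y'|.
\]
This uses the bound on the increments of $\beta-\alpha$, and the fact that a replacement makes the two counts equal. Gronwall's inequality has two consequences. First, for two initial states and one box,
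\begin{equation}\label{eq:lipschitz}
\EE\norm{X(t)-X'(t)}\le e^{Ct}\norm{X(0)-X'(0)}.
\end{equation}
Second, for one initial state and two boxes that contain $\{|x|\le k\}$, the same expectation is at most $C_t\sum_{|x|>k}e^{-|x|}m_x(t)$, which tends to zero as $k\to\infty$. So the limit exists and does not depend on the sequence of boxes, which gives translation invariance. The bound \eqref{eq:lipschitz} is uniform in the box, so it passes to the limit, and so does the Markov property, tested on bounded Lipschitz functions.

If $X(0)$ is constant, the maximum principle applied to \eqref{eq:mean} gives $\sup_{x,t}\EE X_x(t)<\infty$. The sets $\{\xi:\sum_xe^{-|x|/2}\xi_x\le C\}$ are compact, so the time averages are tight. By \eqref{eq:lipschitz} the semigroup preserves bounded Lipschitz functions, so every limit point is stationary. Each limit point is translation invariant because the time averages are.
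\end{proof}

\end{document}
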